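# A short proof of strange duality on ℙ² for sheaves with trivial determinant

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $n\ge r\ge 1$ and work over $\mathbb C$. Let $M$ be the moduli space of semistable sheaves on $\mathbb P^2$ with rank $r$, $c_1=0$ and $c_2=n$. Let $N_d$ be the moduli space of semistable one-dimensional sheaves with degree $d$ and $\chi=0$. Both are integral projective varieties [DLP, LP]. Each carries the determinant line bundle of the other class, written $D^d$ on $M$ and $L$ on $N_d$. Put
$$\Gamma_d=H^0(M,D^d),\qquad V_d=H^0(N_d,L),\qquad \Gamma_0=V_0=\mathbb C .$$
The determinant of cohomology gives a section $\vartheta\in\Gamma_d\otimes V_d$, vanishing where $H^0(G\otimes F)\ne0$. Le Potier conjectured that the induced map $SD:\Gamma_d^*\to V_d$ is an isomorphism.

Danila [Da] and Abe [Ab] treated rank two in low degree. The best general results I know are the two main theorems of Yuan [Y]: $SD$ is an isomorphism for $r=n$, and it is injective for all $n\ge r$. Combined with Yuan's earlier work, they also give an isomorphism when $n=r+1$ or $d\le3$. We give a shorter proof of both theorems, and it yields more.

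**Theorem.** *The map $SD$ is an isomorphism for all $n\ge r\ge1$ and $d\ge1$.*

To my knowledge, surjectivity in this generality is new.

**The method.** As in [Y], we write $\vartheta$ as $\det\sum A_i\otimes B_i$. Schur's lemma shows that this determinant is a perfect pairing, and the case $r=n$ then takes one paragraph (§3.2). In general, the ADHM description proves the duality after inverting the theta function of a line. To remove denominators we glue sections on $N_d$, using one explicit Frobenius splitting.

We use no result of [Y] or of Yuan's earlier papers. We also avoid Drézet's height-zero theory, reflection functors, the Fourier transform, the auxiliary duality map of [Y], and the geometry of Brill–Noether loci. The classical results we quote are stated where they are needed.

The proof of injectivity in [Y, §6.6] identifies sections on a Brill–Noether locus with semi-invariants on its affine closure. This is a projective normality statement, for which I could not find a justification there. Proposition B below replaces that step.

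## 2. The determinant pairing

Let $R^k_{n,d}$ be the space of polynomials $f$ on $\mathrm{Mat}_n^k$ with $f(gAh)=\det(gh)^d f(A)$ for $g,h\in GL_n$. These are the $SL_n\times SL_n$-invariants of degree $m=nd$. Put
$$\Delta(A,B)=\det\sum_i A_i\otimes B_i\ \in\ R^k_{n,d}\otimes R^k_{d,n}.$$
The next lemma is a case of a theorem of Derksen and Weyman [DW]. We prove it directly.

**Lemma 1.** *The tensor $\Delta$ is nondegenerate.*

*Proof.* By Schur–Weyl duality, $P=((\mathbb C^n)^{\otimes m})^{SL_n}$ and $Q=((\mathbb C^d)^{\otimes m})^{SL_d}$ are irreducible $S_m$-modules. Taking invariants in $(\mathrm{Mat}_n^k)^{\otimes m}$ gives
$$(R^k_{n,d})^*=\big((\mathbb C^k)^{\otimes m}\otimes \operatorname{End}P\big)^{S_m}.\tag{1}$$
Evaluation at $A$ corresponds to the family $\hat A=(\hat A_{\mathbf i})$, where $\hat A_{\mathbf i}$ is $A_{i_1}\otimes\dots\otimes A_{i_m}$ restricted and projected to $P$. The same holds for $B$ and $Q$.

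A generator $\epsilon$ of the line $\bigwedge^m(\mathbb C^n\otimes\mathbb C^d)$ lies in $P\otimes Q$ and transforms by the sign character. By Schur's lemma it identifies $Q$ with $P^*\otimes\mathrm{sgn}$, and the dual generator $\epsilon^*$ is $1/\dim P$ times the evaluation map. Hence
$$\Delta(A,B)=\epsilon^*\Big(\big(\textstyle\sum A_i\otimes B_i\big)^{\otimes m}\epsilon\Big)=\dfrac1{\dim P}\displaystyle\sum_{\mathbf i}\operatorname{tr}(\hat A_{\mathbf i}\hat B_{\mathbf i}^{\,t}).\tag{2}$$
The right side is a perfect $S_m$-invariant pairing, so it remains perfect on invariants. ∎

We therefore identify $R^k_{n,d}$ with $(R^k_{d,n})^*$, by the rule $\langle g,\Delta(A,\cdot)\rangle=g(A)$.

## 3. From sheaves to matrices

### 3.1. The dictionary

Write $R_{n,d}=R^3_{n,d}$. Let $z_0,z_1,z_2$ be coordinates on $\mathbb P^2$, with indices read modulo 3. Let $\ell_i=\{z_i=0\}$, and let $\Omega$ be the cotangent bundle.

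For $B\in\mathrm{Mat}_d^3$ put $B(z)=\sum z_iB_i$. On the open set $U_d=\{\det B(z)\not\equiv0\}$ define $F_B$ by
$$0\to\mathcal O(-2)^d\xrightarrow{B(z)}\mathcal O(-1)^d\to F_B\to0 .\tag{3}$$
By Beilinson's theorem, these are exactly the one-dimensional sheaves of degree $d$ with $H^*(F)=0$, and the resolution is canonical. They are semistable, since their subsheaves have $\chi\le0$. They form a dense open subset of $N_d$. The complement of $U_d$ has codimension at least two, so pulling back sections gives an inclusion
$$V_d\subset R_{d,n}.$$

If $G$ is torsion-free and $\mu$-semistable with $c_1=0$, then $G(-2)$ and $G(-1)$ have only $H^1$, of dimension $c_2(G)$. Multiplication by the $z_i$ gives a triple $A(G)$ of square matrices
$$A_i:H^1(G(-2))\to H^1(G(-1)).$$
The matrix $A_i$ is invertible exactly when $G|_{\ell_i}$ is trivial. Applied in families, $g\mapsto g(A(G))$ defines a ring homomorphism
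$$\gamma:\ R=\bigoplus_d R_{n,d}\longrightarrow\Gamma=\bigoplus_d\Gamma_d .$$
Tensoring (3) with $G$ gives $\vartheta(G,F_B)=\Delta(A(G),B)$. Thus $\gamma$ factors as
$$R_{n,d}=R_{d,n}^*\twoheadrightarrow V_d^*\xrightarrow{\ \tau\ }\Gamma_d,\tag{4}$$
where $\tau$ is the transpose of $SD$. We must show that $\tau$ is bijective.

### 3.2. The case $r=n$

Put $\eta_i=z_{i+1}dz_{i+2}-z_{i+2}dz_{i+1}$, and let $G_A$ be the cokernel of
$$\textstyle\sum A_i\eta_i:\mathcal O(-1)^n\to\Omega(1)^n .$$
If $A_i$ is invertible, this map is fibrewise injective along $\ell_i$ and $G_A|_{\ell_i}$ is trivial. So $G_A$ is torsion-free and $\mu$-semistable. Since $H^*(G_A)=0$, its subsheaves of degree zero have $\chi\le0$, and it is semistable. By Beilinson's theorem, $A\mapsto G_A$ and $G\mapsto A(G)$ are mutually inverse. The triples with no invertible $A_i$ have codimension three, so pulling back sections along $A\mapsto G_A$ gives an inverse to $\gamma$. By (4), $\tau$ is bijective. This proves Yuan's first theorem.

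### 3.3. The general case

Put $\theta_i=\det A_i\in R_{n,1}$. Let $e_i\in\mathrm{Mat}_1^3$ be the $i$-th unit triple, so that $F_{e_i}=\mathcal O_{\ell_i}(-1)$. The morphism
$$\iota_i:N_{d-1}\to N_d,\qquad F\mapsto F\oplus\mathcal O_{\ell_i}(-1),$$
pulls $L$ back to $L$. It induces commuting maps
$$\rho_i:V_d\to V_{d-1},\qquad (\rho_if)(B)=f(B\oplus e_i).$$
Since $\Delta(A,B\oplus e_i)=\theta_i(A)\Delta(A,B)$, multiplication by $\theta_i$ is the transpose of $\rho_i$. Hence $\bigoplus V_d^*$ is a $\mathbb C[\theta_0,\theta_1,\theta_2]$-module, and the maps in (4) are module maps.

**Proposition A.** *For each $i$, every element of $\ker\tau$ or $\operatorname{coker}\tau$ is killed by a power of $\theta_i$.*

**Proposition B.** *The map $\rho_1:V_d\to V_{d-1}$ is onto for $d\ge1$. If $d\ge2$ and $f_1,f_2\in V_{d-1}$ satisfy $\rho_2f_1=\rho_1f_2$, then some $f\in V_d$ has $\rho_1f=f_1$ and $\rho_2f=f_2$.*

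*Proof of the Theorem.* The dual of Proposition B says two things about $\bigoplus V_d^*$. Multiplication by $\theta_1$ is injective. Moreover, $\theta_2a=\theta_1b$ implies $(a,b)=(\theta_1c,\theta_2c)$ for some $c$.

The first statement and Proposition A show that $\tau$ is injective. Suppose it is not surjective. By Proposition A there is then an $s\notin\operatorname{im}\tau$ with $\theta_1s=\tau(a)$ and $\theta_2s=\tau(b)$. Injectivity gives $\theta_2a=\theta_1b$, so $a=\theta_1c$. As $\Gamma$ is a domain in which $\theta_1\neq0$, we get $s=\tau(c)$, a contradiction. ∎

## 4. Proof of Proposition A

By symmetry take $i=0$. Setting $A=(1,X,Y)$ identifies the degree-zero part of $R[\theta_0^{-1}]$ with $\mathbb C[X,Y]^{GL_n}$, where $\mathbb C[X,Y]$ denotes the polynomial ring in the matrix entries. Let $M_0=\{\theta_0\ne0\}\subset M$. Let $\mathfrak I\subset\mathbb C[X,Y]$ be generated by the $(r+1)$-minors of $[X,Y]$.

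We use two standard facts about the ADHM scheme
$$\mathcal Z=\{[X,Y]+IJ=0\},\qquad I\in\mathrm{Mat}_{n\times r},\quad J\in\mathrm{Mat}_{r\times n}.$$

* Torsion-free sheaves of rank $r$ with $c_2=n$, trivial on $\ell_0$, correspond to the $GL_n\times GL_r$-orbits in $\mathcal Z$ for which $\operatorname{im}I$ generates $\mathbb C^n$ under $X,Y$ [N, Ch. 2]. The sheaf $G$ is the cohomology of the monad with maps
$$a=(z_0X-z_1,\ z_0Y-z_2,\ z_0J)^t,\qquad b=(z_2-z_0Y,\ z_0X-z_1,\ z_0I).$$
One has $A(G)\cong(1,X,Y)$. Indeed, writing $a=\sum z_ia_i$ and $b=\sum z_ib_i$, and chasing the Čech cocycle $1/z_0z_1z_2$ through the monad, one finds $A_i=b_{i+1}a_{i+2}$.

* The scheme $\mathcal Z$ is reduced ([CB1] for $r\ge2$, [GG] for $r=1$), and $\mathcal Z/\!/GL_n$ is a normal variety [CB2, Theorem 1.1].

**Lemma 2.** *The map $\gamma$ induces an isomorphism $(\mathbb C[X,Y]/\mathfrak I)^{GL_n}\cong\mathcal O(M_0)$.*

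*Proof.* By the fundamental theorems of invariant theory for $GL_r$, the left side is the coordinate ring of the normal variety $\mathcal D=\mathcal Z/\!/(GL_n\times GL_r)$. So it suffices to show that $M_0\to\mathcal D$ is proper and birational.

*Properness.* A semistable $G$ restricts to a semistable bundle on some smooth plane curve $C$ [HL, §7.2]. By Faltings' criterion [F], every semistable bundle on $C$ has vanishing cohomology after tensoring with some nonzero bundle $F$. Apply this to $G|_C\oplus\mathcal O_C$. Then $F=F_B$ for some $B$, and $\Delta(A(G),B)\ne0$. So $\gamma$ defines a morphism $M\to\operatorname{Proj}R$. It is proper, and it remains so over $\theta_0\ne0$.

*Birationality.* For $r=1$ the map is the Hilbert–Chow morphism [N, Ch. 2]. Let $r\ge2$. Consider the pairs $(X,Y)$ with $\operatorname{rk}[X,Y]=r$ that are simple, meaning that they have no nontrivial common invariant subspace. Their orbits form an open subset of $\mathcal D$. It is nonempty: take $X=\operatorname{diag}(x_i)$ with distinct entries, and let $Y_{ij}$ be $1/(x_i-x_j)$ for $i\not\equiv j \pmod r$ and $0$ otherwise.

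Such a pair determines $(I,J)$ up to $GL_r$, and hence exactly one sheaf $G$. It remains to see that $G$ is stable. It is $\mu$-semistable, being trivial on a line. Suppose $0\to G'\to G\to G''\to0$ is exact with $G',G''$ torsion-free, of degree zero and of rank less than $r$. Then $0\to A(G')\to A(G)\to A(G'')\to0$ is exact. Simplicity forces $A(G)\cong A(G')$ or $A(G)\cong A(G'')$. The ADHM equation for that sheaf gives $\operatorname{rk}[X,Y]<r$, a contradiction. ∎

Lemma 2 proves Proposition A for the cokernel. For the kernel we must show that the rank equations annihilate $V_d$. Regard $\mathrm{Mat}_n^9$ as $\mathrm{Mat}_{3n}$, and likewise for $d$.

**Lemma 3.** *Suppose $g\in R^9_{n,d}$ vanishes on matrices of rank at most $w$. Suppose $f\in R^9_{d,n}$ has degree at most $w$ on every affine line whose direction has rank one. Then $\langle g,f\rangle=0$.*

*Proof.* Say that a polynomial in a square matrix has type $\mu$ if it is a linear combination of matrix coefficients of the Schur functor $S_\mu$. By the Cauchy formula, the types are pairwise nonisomorphic irreducible $GL\times GL$-modules whose sum is the polynomial ring. Type $\mu$ contains the product of the leading principal minors of sizes $\mu'_1,\mu'_2,\dots$, where $\mu'$ is the transposed partition. This product has degree $\mu_1$ in the top left entry, and it is nonzero on some matrix of rank $\mu'_1$. Both hypotheses define $GL\times GL$-submodules. So $g$ involves only types with $\mu_1'>w$, and $f$ only types with $\mu_1\le w$.

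For $k=9$, the space (1) is $\operatorname{End}_{S_m}((\mathbb C^3)^{\otimes m}\otimes P)$. By Schur–Weyl duality, its $\mu$-isotypic block is dual to the semi-invariants of type $\mu$. The pairing (2) is the trace pairing, and $Q=P^*\otimes\mathrm{sgn}$. Hence type $\mu$ pairs only with type $\mu'$. ∎

Define $S:\mathrm{Mat}_n^3\to\mathrm{Mat}_{3n}$ and $S^*:\mathrm{Mat}_{3d}\to\mathrm{Mat}_d^3$ by
$$S(A)_{jk}=\sum_i\varepsilon_{ijk}A_i,\qquad S^*(Z)_i=\sum_{j,k}\varepsilon_{ijk}Z_{jk},$$
where $\varepsilon$ is the alternating symbol. The matrix $S(A)$ goes back to Barth, Hulek and Strassen. Since $\Delta(S(A),Z)=\Delta(A,S^*(Z))$, we have
$$\langle g\circ S,f\rangle=\langle g,f\circ S^*\rangle.\tag{5}$$

**Lemma 4.** *If $f\in V_d$ and $Z$ has rank one, then $f(B+sS^*(Z))$ has degree at most $2n+r$ in $s$.*

*Proof.* Since $\deg f=nd$, we may assume $d\ge3$. We may also take $B$ and $Z$ general. Write $S^*(Z)(z)=T\Lambda T'$, where $T$ is $d\times3$, $T'$ is $3\times d$, and $\Lambda=(\sum_i\varepsilon_{ijk}z_i)_{jk}$. The Koszul map $\Lambda$ factors as $\mathcal O(-2)^3\twoheadrightarrow\Omega\hookrightarrow\mathcal O(-1)^3$. So $T\Lambda T'=\beta\alpha$ factors through $\Omega$. Consider
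$$\Phi_t=\begin{pmatrix}B(z)&\beta\\ \alpha&-t\end{pmatrix}:\ \mathcal O(-2)^d\oplus\Omega\to\mathcal O(-1)^d\oplus\Omega .$$

The map $\Phi_0$ is injective with semistable cokernel. This is an open condition, so one example suffices. Let $T,T'$ be the inclusion of and projection to the first three coordinates, and let $B=B'\oplus B''$ with $B'$ of size three. For general $B',B''$ the cokernel is $\mathcal O_C\oplus F_{B''}$, where $C$ is the cubic $z^tB'(z)z=0$.

Thus $\operatorname{coker}\Phi_t$ is a flat family of semistable sheaves near $t=0$, and its resolution trivializes the pullback of $L$. For $t\ne0$, cancelling $\Omega$ gives the resolution (3) for $B+t^{-1}S^*(Z)$. The two trivializations differ by the determinant of $-t$ on $H^1(G\otimes\Omega)$, for $G\in M$. This is the only cohomology of $G\otimes\Omega$, and it has dimension $2n+r$ by the Euler sequence. So $t^{2n+r}f(B+t^{-1}S^*(Z))$ is regular at $t=0$. ∎

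Now let $g\in R_{n,d}$ with $\gamma(g)=0$. By Lemma 2, $g(1,X,Y)\in\mathfrak I$. Row and column operations reduce $S(1,X,Y)$ to $1_{2n}\oplus[X,Y]$. So some $\theta_0^jg$ lies in the ideal of $(2n+r+1)$-minors of $S(A)$. By reductivity, $\theta_0^jg=\tilde g\circ S$ for a semi-invariant $\tilde g$ vanishing on matrices of rank at most $2n+r$. Lemmas 3 and 4, together with (5), show that $\theta_0^jg$ annihilates $V_{d+j}$. By (4), this proves Proposition A for the kernel. ∎

## 5. Proof of Proposition B

Put $N=N_d$, and let $W_i=\iota_i(N_{d-1})$ with its reduced structure. Let $H$ be the pullback of $\mathcal O(1)$ under the support map $N\to|\mathcal O(d)|$. For $d\le2$ this map is an isomorphism [LP], $L=\mathcal O(n)$, and the $W_i$ are linear subspaces. The proposition is then clear.

Assume $d\ge3$. We use Le Potier's description of $N$ ([LP]; see also [W, §2]). It is locally factorial of dimension $d^2+1$. Its Picard group is freely generated by $H$ and the divisor $\Theta=\{h^0(F)\ne0\}$. Over a smooth curve the support map has an abelian variety as fibre, and $\Theta$ restricts there to the theta divisor.

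We have $L=r\Theta+nH$. An ample class has positive $\Theta$-coefficient and $H$ is nef, so $L+jH$ is ample for $j\gg0$.

### Step 1. A volume form

Let $\sigma\in H^0(N,3dH)$ be the product of the $3d$ coefficients of the support equation at the monomials not divisible by $z_0z_1z_2$. On $U_d$ the support equation is $\det B(z)$, and the rational volume form $dB/\sigma$ is invariant under $GL_d\times GL_d$.

Over stable sheaves, $U_d\to N\setminus\Theta$ is a principal bundle for $(GL_d\times GL_d)/\mathbb G_m$. The strictly semistable locus has codimension at least two, by the dimension formula. So dividing $dB/\sigma$ by an invariant volume form on the group gives a rational top form $\omega$ on $N$, with $E=\operatorname{div}\omega+\operatorname{div}\sigma$ supported on $\Theta$.

The class of $E$ is trivial on a general abelian fibre, so $E$ is the divisor of a rational section of some $kH$. This section pulls back to a nowhere vanishing function on $U_d$, which must be constant. Hence $k=0$ and $E=0$, that is,
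$$\operatorname{div}\omega=-\operatorname{div}\sigma.\tag{6}$$

### Step 2. Its leading term

Take $B=(1,X,Y)$ with $X=\operatorname{diag}(x_1,\dots,x_d)$ and $Y=(y_{ik})$, where all $x_i$ and $y_{ik}$ are nonzero. Modulo conjugation by diagonal matrices, these triples form a torus $\mathbb T$. The map $\mathbb T\to N$ is dominant and generically finite. By Weyl's integration formula, $\omega$ pulls back to $u\,\omega_{\mathbb T}$, where $\omega_{\mathbb T}$ is an invariant volume form and
$$u=\frac{\prod_{i<k}(x_i-x_k)^2\,\prod_i x_i\,\prod_{i,k}y_{ik}}{\sigma(1,X,Y)} .$$
Scale $\omega$ so that $\omega_{\mathbb T}=\bigwedge d\log t_a$ for a basis $(t_a)$ of characters.

Order monomials lexicographically in $x_1>\dots>x_d$, and then by giving $y_{ik}$ the weight $-(i+k)^2$. Write $Y_K$ for the principal submatrix on an index set $K$, and $x_K=\prod_{i\in K}x_i$. The nonconstant factors of $\sigma(1,X,Y)$ are as follows, with sums over the sets $K$ of size $j$.

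| factor | range | leading monomial |
|---|---|---|
| $\sum x_K$ | $1\le j\le d$ | $x_1\cdots x_j$ |
| $\sum\det Y_K$ | $1\le j\le d$ | $\prod_{i+k=j+1}y_{ik}$ |
| $\sum x_K\det Y_{K^c}$ | $1\le j<d$ | $x_1\cdots x_j\prod_{i+k=d+j+1}y_{ik}$ |

The last two rows hold because numbers with a given sum have the least sum of squares when they are equal. Multiplying, we find that **the numerator and denominator of $u$ have the same leading monomial**, namely $\prod x_i^{2(d-i)+1}\prod y_{ik}$. In particular $\deg_{x_1}u=0$.

Now divide the first row of $B(z)$ by $x_1$ and let $x_1\to\infty$. That row tends to $(z_1,0,\dots,0)$. The limit sheaf is therefore S-equivalent to $\mathcal O_{\ell_1}(-1)\oplus F_{B'}$, where $B'$ omits the first row and column. So $\mathbb T\to N$ extends over the divisor $x_1=\infty$ and maps it dominantly to $W_1$. For $f$ regular at the generic point of $W_1$, this gives
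$$f|_{W_1}=0\iff\deg_{x_1}f<0.\tag{7}$$

### Step 3. A Frobenius splitting

We follow the method of Mehta and Ramanathan [MR]. Detecting a splitting by a leading monomial is also a known device [K]. For other splittings of moduli of sheaves on surfaces, see [P].

Proposition B is a statement about the ranks of linear maps between $V_d$, $V_{d-1}^{\oplus2}$ and $V_{d-2}$. Spread the varieties, maps and sections above over a finitely generated subring of $\mathbb C$, and pass to a general geometric closed fibre. This preserves those ranks, normality, ampleness and the conclusions of Steps 1 and 2. It also preserves the following facts:

* $\mathbb T\to N$ is generically étale.
* $\iota_i:N_{d-1}\to W_i$ is finite, bijective and birational.
* $\iota_1\iota_2$ maps $N_{d-2}$ onto $W_1\cap W_2$.

In characteristic zero, the last two follow from the uniqueness of Jordan–Hölder factors. So we may work over an algebraically closed field of large characteristic $p$.

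Let $\mathcal C$ be the Cartier operator on rational top forms [BK, §1.3]. It is additive and satisfies $\mathcal C(f^p\eta)=f\,\mathcal C(\eta)$. It preserves regularity on the smooth locus and commutes with étale pullback. For a character $t$ of $\mathbb T$, it sends $t\,\omega_{\mathbb T}$ to $t^{1/p}\omega_{\mathbb T}$ if $t$ is a $p$-th power, and to $0$ otherwise. For a rational function $f$ on $N$, set
$$\phi(f)=\mathcal C(f\omega)/\omega .$$
By (6), locally on the smooth locus $\omega=\eta/\sigma$ with $\eta$ nowhere vanishing. Then $\phi(f)=\mathcal C(f\sigma^{p-1}\eta)/\eta$. Since $N$ is normal,
$$\phi(f)\text{ is regular wherever }f\sigma^{p-1}\text{ is.}\tag{8}$$

On $\mathbb T$, write $fu=a/b$ with Laurent polynomials $a,b$. Then
$$\phi(f)=\frac{\mathcal C(ab^{p-1}\omega_{\mathbb T})}{b\,u\,\omega_{\mathbb T}} .$$
For $f=1$, the leading monomial of $ab^{p-1}$ is a $p$-th power, by Step 2. So $\phi(1)$ is a nonzero global function on $N$, hence a constant. Rescale $\phi$ so that $\phi(1)=1$. Now $\phi$ is a Frobenius splitting: $\phi(f^p)=f$.

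The same formula gives $\deg_{x_1}\phi(f)\le\frac1p\deg_{x_1}f$. By (7), $\phi$ preserves the ideal of $W_1$. Exchanging $z_1$ and $z_2$ preserves $\omega$ up to sign, so $\phi$ also preserves the ideal of $W_2$.

Consequently $W_1$, $W_2$ and the scheme $W_1\cap W_2$ are split. A split scheme is reduced and weakly normal, so any finite bijective birational map onto it from a reduced scheme is an isomorphism [BK, §1.2]. Thus $W_i\cong N_{d-1}$, and $W_1\cap W_2$ is reduced. Sections $f_1,f_2$ with $\rho_2f_1=\rho_1f_2$ therefore glue to a section of $L$ on $W_1\cup W_2$.

### Step 4. Extending sections

Let $W$ be $W_1$ or $W_1\cup W_2$. It remains to extend sections of $L|_W$ to $N$. We do this for $L_j=L+jH$, by descending induction on $j$. The rule $\phi(fe^p)=\phi(f)e$, for a local frame $e$, takes rational sections of $L_j^{\otimes p}$ to rational sections of $L_j$. Let $s\in H^0(W,L_j)$.

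If $s^p$ extends to a section $a$, then $\phi(a)$ extends $s$. When $L_j$ is ample, some $s^{p^k}$ extends by Serre vanishing, and hence so does $s$. This starts the induction.

For the inductive step, let $h_1,h_2\in H^0(N,H)$ be the coefficients of $z_1z_2^{d-1}$ and $z_1^2z_2^{d-2}$ in the support equation. They are distinct factors of $\sigma$. Since $d\ge3$, neither vanishes identically on $W_1$ or on $W_2$. By induction, $h_1s$ and $h_2s$ extend to sections $a_1,a_2$ of $L_{j+1}$. The rational section
$$a=(a_1/h_1)^{p-1}(a_2/h_2)$$
restricts to $s^p$ at the generic points of $W$, and $a\sigma^{p-1}$ is regular. By (8), $\phi(a)$ is a regular section of $L_j$, and it extends $s$.

Taking $j=0$ proves Proposition B and completes the proof of the Theorem. ∎
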